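\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\bad}{\operatorname{bad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\AW}{\operatorname{AW}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\EH}{\overline{EH}_b}
\newcommand{\RP}{\mathbb{RP}^2}
\newcommand{\eps}{\varepsilon}

\title{Higher bounded cohomology of surface diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

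\begin{abstract}
Let $S$ be a closed surface of genus $g\ge1$, orientable or not. We prove that the reduced exact bounded cohomology of $\Diff_0(S)$ and of $\Homeo_0(S)$ is infinite-dimensional in every degree $n$ with $2\le n\le\max\{3,6g-6\}$. The case $n=2$ is the known existence of infinitely many independent quasimorphisms. More precisely, the entire bounded cohomology of a product of $\max\{1,2g-2\}$ free groups of rank two splits off. The main tool is an extension theorem for bounded classes that applies to every group action satisfying the Bestvina--Fujiwara condition, with no properness assumption.
\end{abstract}

\maketitle

\section{Introduction}

All groups are discrete and all cohomology has trivial real coefficients. Let $Q(G)$ be the space of homogeneous quasimorphisms on $G$. Let $\EH^n(G)$ be the kernel of the comparison map $H_b^n(G)\to H^n(G)$ modulo its classes of seminorm zero. Thus $\EH^2(G)=Q(G)/H^1(G)$ is the space of nontrivial quasimorphisms. We write $F_2$ for the free group of rank two. The genus of a nonorientable surface is its number of crosscaps.

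\subsection*{Previous results}
Bowden, Hensel and Webb \cite{BHW} proved that $\EH^2(\Diff_0(S))$ and $\EH^2(\Homeo_0(S))$ are infinite-dimensional for closed orientable $S$ of positive genus. Kimura and Kuno \cite{KK} proved this for closed nonorientable surfaces of genus at least three. B\"oke treated the Klein bottle \cite{Bo1} and the projective plane \cite{Bo2}. Jia and Long \cite{JL} constructed further quasimorphisms, associated with subsurfaces of orientable surfaces. All these results concern degree two. For the sphere, Monod and Nariman \cite{MN} proved that $H_b^2$ and $H_b^3$ of both groups vanish.

Classes of higher degree are known for \emph{measure-preserving} transformation groups, by work of Brandenbursky--Marcinkowski \cite{BM}, Nitsche \cite{Ni} and others, and recently in all degrees by Brandenbursky \cite{Br1,Br2}. Those constructions integrate against the invariant measure, so they do not apply to $\Diff_0(S)$. Classes of degree three are also known for acylindrically hyperbolic groups, by Frigerio, Pozzetti and Sisto \cite{FPS}. This does not apply either, because $\Diff_0(S)$ and $\Homeo_0(S)$ are simple. We know of no earlier nonvanishing result in any degree $n\ge3$ for these two groups when $S$ is closed.

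\subsection*{New results}
Say that a group $G$ has \emph{property $(\mathrm E_k)$} if it contains a subgroup $K\cong(F_2)^k$ such that:
\begin{enumerate}
\item the restriction $Q(G)\to Q(K)$ is surjective;
\item for every $n$, the restriction $H_b^n(G)\to H_b^n(K)$ has a bounded linear right inverse;
\item $\dim\EH^n(G)\ge 2^{\aleph_0}$ for every $n$ with $2\le n\le 3k$.
\end{enumerate}

\begin{mainthm}\label{A}
Let $S$ be a closed connected surface of genus $g\ge1$, orientable or not, and let $\Diff_0(S)\le G\le\Homeo_0(S)$. Then $G$ has property $(\mathrm E_k)$ with $k=\max\{1,2g-2\}$. In particular,
\[
\dim\EH^n(G)\ge2^{\aleph_0}\qquad\text{for all }\ 2\le n\le\max\{3,\,6g-6\}.
\]
\end{mainthm}

The main theorem of \cite{KK} is the case $n=2$, with $S$ nonorientable and $g\ge3$. Together with \cite{MN}, Theorem~\ref{A} settles degree three for all closed surfaces: $H_b^3(\Diff_0(S))$ and $H_b^3(\Homeo_0(S))$ vanish if $S$ is the sphere, and are infinite-dimensional otherwise. We do not prove nonvanishing above the stated range. By (2), it would follow in any degree in which $H_b^n(F_2)\ne0$, which is an open problem for $n\ge4$.

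For $g\ge2$, Theorem~\ref{A} is a special case of the following.

\begin{mainthm}\label{B}
Let $S$ be a connected surface without boundary, not necessarily compact. Let $G$ be a group of homeomorphisms of $S$ isotopic to the identity that contains the time-one maps of all compactly supported smooth isotopies. If $S$ contains $k\ge1$ disjoint compact $\pi_1$-injective subsurfaces, each a pair of pants or a M\"obius band, then $G$ has property $(\mathrm E_k)$. In particular, if $\pi_1(S)$ is not finitely generated, then $\EH^n(G)$ is infinite-dimensional for every $n\ge2$.
\end{mainthm}

The method also strengthens the criterion of Bestvina and Fujiwara \cite[Theorem~1]{BF}, which gives $\dim\EH^2(G)=\infty$ under the hypothesis below.

\begin{mainthm}\label{C}
Let $G$ act on a hyperbolic graph with two independent loxodromic elements $g_1\not\sim g_2$ in the sense of \cite{BF}. Then $G$ has property $(\mathrm E_1)$. In particular, $\EH^3(G)$ is infinite-dimensional.
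\end{mainthm}

\subsection*{Method and credit}
As in \cite{Brooks,BF}, we look for translates of fixed segments along a geodesic. We record them in order, which produces an element of $F_2$. Whether a translate lies along a geodesic depends on a threshold, and for any one threshold the resulting words may be badly inconsistent. The key point is that the inconsistency is bounded \emph{on average} when the threshold is measured in a visual metric. This replaces the hyperbolic embedding hypothesis in the extension theorems of \cite{HO,FPS}. To apply it, we use covering spaces to attach to each pair of pants an action on the torus, and to each M\"obius band an action on the projective plane.

Building primitives by summation along a geodesic is in the spirit of \cite{AB}. Products of free groups are used to reach high degrees in \cite{Lo,Ni,Br1}. Approximating a space of actual curves by curve graphs of punctured surfaces is an idea of \cite{BHW}.

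\section{Conventions}

Let $C_n(G)$ be the normalized bar complex with real coefficients. It is spanned by the tuples $(g_0,\dots,g_n)$ modulo left translation, and a tuple with two equal consecutive entries is zero. We give it the $\ell^1$-norm and write $\widehat C_n(G)$ for its completion. Its algebraic dual computes $H^*(G)$. Its continuous dual computes $H_b^*(G)$, with a seminorm equivalent to the usual one.

The Alexander--Whitney map $\AW\colon C_*(G\times H)\to C_*(G)\otimes C_*(H)$ and the shuffle map $\sh$ in the other direction are natural chain maps. One has $\AW\circ\sh=\id$, and $\sh\circ\AW$ is naturally homotopic to the identity \cite{EM}. These maps and this homotopy are given by universal finite formulas, so they are bounded in each degree.

The Gromov product is $(x|y)_z=\frac12(d(x,z)+d(y,z)-d(x,y))$. For a geodesic hyperbolic space $X$ we choose $\delta>0$ such that
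\[
(x|y)_z\ge\min\{(x|u)_z,(u|y)_z\}-\delta
\]
for all points, and such that two points of a geodesic triangle with the same image in the comparison tripod are at distance at most $\delta$. We write $\mathcal N_R$ for the closed $R$-neighbourhood.

\begin{definition}
Let $G$ act isometrically on $X$, and let $o\in X$. Loxodromic elements $f,f'\in G$ are \emph{related} if, for some $R$, the sets
\[
\mathcal N_R(\langle f\rangle o)\cap g\,\mathcal N_R(\langle f'\rangle o),\qquad g\in G,
\]
have unbounded diameters. Otherwise they are \emph{unrelated}.
\end{definition}

In the notation of \cite{BF}, unrelated means $f\not\sim f'$ and $f\not\sim f'^{-1}$.

\section{The extension theorem}

\begin{proposition}\label{ext}
Let $G$ act isometrically on a geodesic hyperbolic space $X$, let $o\in X$, and let $f_1,\dots,f_6\in G$ be pairwise unrelated loxodromic elements. For large $N$, the elements
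\[
a=f_1^Nf_2^Nf_3^N,\qquad b=f_4^Nf_5^Nf_6^N
\]
freely generate a subgroup $F$ whose orbit map $g\mapsto go$ is injective. Moreover:
\begin{enumerate}
\item[(i)] There are linear maps $\Psi\colon C_n(G)\to C_{n+1}(F)$, $n\ge1$, with $\Psi(g_0,\dots,g_n)$ depending only on $(g_0o,\dots,g_no)$, such that for each $n\ge2$ the map
\[
\Theta=\partial\Psi+\Psi\partial\colon C_n(G)\to C_n(F)
\]
is bounded and is the identity on $C_n(F)$.
\item[(ii)] Every $\phi\in Q(F)$ extends to a quasimorphism on $G$ whose value at $g$ depends only on $go$.
\end{enumerate}
\end{proposition}

The proof occupies this section.

\subsection{The free subgroup and the constants}\label{constants}
The orbits $O_i=\langle f_i\rangle o$ are quasi-geodesics. For $i\ne j$, the products $(f_i^lo\,|\,f_j^{l'}o)_o$ are bounded independently of $l,l'\in\mathbb Z$. Otherwise the Morse lemma would show that $f_i$ and $f_j$ are related.

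Let $g\neq g'$ be elements of the abstract free group on $a,b$. Write $g^{-1}g'$ as a reduced word and expand each letter into three syllables $f_i^{\pm N}$. Consecutive syllables have different indices. The prefixes therefore define a broken geodesic from $go$ to $g'o$ with uniformly bounded Gromov products at its corners, and its sides are long when $N$ is large. By the local-to-global property of such paths and the Morse lemma, there are constants $R_0,R$, independent of $g,g'$ and of large $N$, with the following property.

\begin{quote}
Any geodesic $[go,g'o]$ can be cut into consecutive \emph{pieces}, one for each syllable. Each cut point is within $R_0$ of the corresponding corner. The piece of a syllable $f_i^{\pm N}$ lies in the $R$-neighbourhood of a translate of $O_i$. The lengths of the pieces tend to infinity with $N$, uniformly.
\end{quote}

This proves freeness and injectivity of the orbit map. The ordered pairs of indices
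\begin{equation}\label{pairs}
(1,2),\quad(2,1),\quad(4,5),\quad(5,4)
\end{equation}
occur at exactly one cut point inside each letter $a,a^{-1},b,b^{-1}$ respectively, and at no other cut point. Call this the \emph{distinguished point} of the letter.

A geodesic segment has \emph{strict type $i$} if it lies in the $R$-neighbourhood of a $G$-translate of $O_i$. It has \emph{type $i$} if it lies in the $(R+2\delta)$-neighbourhood of such a translate. Since the $f_i$ are unrelated, there is $B\ge1$ such that a segment of length at least $B$ has at most one type.

Fix a small $\eps>0$. Let $\rho_z(x,y)$ be the infimum of $\sum_{j=1}^l e^{-\eps(u_{j-1}|u_j)_z}$ over all sequences $x=u_0,\dots,u_l=y$ in $X$ with $l\ge1$. This function is symmetric in $x,y$, satisfies the triangle inequality, and is invariant under isometries applied to $x,y,z$. For $\eps$ small in terms of $\delta$, the standard estimate for visual metrics \cite[\S5]{Va} gives
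\begin{equation}\label{visual}
\tfrac12e^{-\eps(x|y)_z}\le\rho_z(x,y)\le e^{-\eps(x|y)_z}.
\end{equation}
Put
\[
C_0=\eps^{-1}\log6,\quad D=B+6\delta,\quad L=100(D+C_0),\quad \eta=e^{-\eps L},\quad I=(2\eta,3\eta].
\]
None of these depends on $N$. Now take $N$ so large that all pieces are longer than $10(L+R_0)$.

For $x,y\in X$ let $\pos_{xy}(u)=(u|y)_x$. This function of $u$ is $1$-Lipschitz, and expanding the definitions gives
\begin{equation}\label{pos}
\pos_{xy}(u)-\pos_{xy}(z)=(u|y)_z-(u|x)_z .
\end{equation}

\subsection{Markers and clusters}
A \emph{marker} is an oriented geodesic segment $m=[p,q]$ of length $2L$ whose two halves have strict types forming one of the pairs \eqref{pairs}. Its \emph{label} $s_m$ is $a,a^{-1},b$ or $b^{-1}$ accordingly, and its \emph{centre} is its midpoint $z$. The reversed marker $\bar m$ has label $s_m^{-1}$.

Fix a threshold $t\in I$. A point $u$ is \emph{behind} $m$ if $\rho_z(u,p)<t$, and \emph{ahead of} $m$ if $\rho_z(u,q)<t$. By \eqref{visual}, these conditions imply $(u|p)_z>L-C_0$ and $(u|q)_z>L-C_0$ respectively. The marker is \emph{active} for $(x,y)$ if $x$ is behind it and $y$ is ahead of it, that is, if
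\[
r_m(x,y):=\max\{\rho_z(x,p),\rho_z(y,q)\}<t .
\]

\begin{lemma}\label{geom}
Let $m$, with centre $z$, be active for $(x,y)$. Write $\pos=\pos_{xy}$.
\begin{enumerate}
\item[(a)] $(x|y)_z\le2\delta$, and $x\neq y$.
\item[(b)] If $u$ is ahead of $m$, then $\pos(u)\ge\pos(z)+L/2$. If $u$ is behind $m$, then $\pos(u)\le\pos(z)-L/2$.
\item[(c)] Let $\hat z\in[x,y]$ be at distance $\pos(z)$ from $x$. Then $d(z,\hat z)\le3\delta$. The geodesic $[x,y]$ contains segments of length $L/2$ ending and starting at $\hat z$, and they have the types of the first and second half of $m$ respectively.
\item[(d)] Let $m'$, with centre $z'$, also be active for $(x,y)$. Then either $d(z,z')\le D$ and $s_m=s_{m'}$, or $|\pos(z)-\pos(z')|>L/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $0=(p|q)_z\ge\min\{(p|x)_z,(x|y)_z,(y|q)_z\}-2\delta$, and the two outer terms exceed $2\delta$. Also $(x|x)_z\ge(x|p)_z>2\delta$, so $x\ne y$.

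(b) If $u$ is ahead of $m$, then $(u|y)_z\ge L-C_0-\delta$. Also $(u|x)_z\le2\delta$, by (a) for $(x,u)$. Apply \eqref{pos}. The other case is symmetric.

(c) Thinness of the triangle $xyz$ gives $d(z,\hat z)\le(x|y)_z+\delta\le3\delta$. We have $d(\hat z,y)=d(z,y)-(x|y)_z\ge L/2$. For $0\le l\le L/2$, the point of $[\hat z,y]$ at distance $l$ from $\hat z$ is $\delta$-close to the point of $[z,y]$ at distance $l+(x|y)_z$ from $z$. The latter is $\delta$-close to $[z,q]$, because $l+2\delta\le(y|q)_z$. The other side is symmetric.

(d) We may assume $l=\pos(z')-\pos(z)\ge0$. Use the segments from (c). If $B\le l\le L/2-B$, the segment starting at $\hat z$ overlaps each of the two segments at $\hat z'$ in length at least $B$. This is impossible, since those two have different types. If $l<B$, the segments starting at $\hat z$ and $\hat z'$ overlap in length at least $B$. Then the second halves of $m$ and $m'$ have the same type, so $s_m=s_{m'}$, and $d(z,z')\le B+6\delta=D$. In the remaining case, $l>L/2-B>L/3$.
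\end{proof}

By (d), having centres within $D$ of each other is an equivalence relation on the markers active for $(x,y)$. Its classes are the \emph{clusters} of $(x,y)$. There are finitely many, each cluster $e$ has a label $s_e$, and they are linearly ordered by $\pos_{xy}$. Note that
\[
\pos_{xy}(z)=d(x,z)-(x|y)_z=d(x,y)-d(y,z)+(x|y)_z .
\]
So, by (a) and (d),
\begin{equation}\label{order}
\text{clusters are ordered by increasing distance from $x$, and by decreasing distance from $y$.}
\end{equation}
Here distances are measured to the centre of any marker in the cluster.

Let $w(x,y)\in F$ be the ordered product of the labels of the clusters of $(x,y)$. If $m$ is active for $(x,y)$, write
\[
w(x,y)=w_m^-(x,y)\;s_m\;w_m^+(x,y),
\]
where $w^-_m$ and $w^+_m$ are the products over the clusters before and after that of $m$. For a cluster $e$ of $(x,y)$, define $\pi_e\colon X\to F$ by
\[
\pi_e(u)=\begin{cases}
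s_m\,w_m^+(x,u)&\text{if $u$ is ahead of some $m\in e$},\\
w_m^-(u,y)^{-1}&\text{if $u$ is behind some $m\in e$},\\
1&\text{otherwise.}
\end{cases}
\]
The first two cases are exclusive by Lemma~\ref{geom}(b). The choice of $m$ does not matter, since two choices have centres within $D$. The map $\pi_e$ also depends on $(x,y)$ and $t$, which we suppress.

On the orbit of $F$, this construction recovers the Cayley tree.

\begin{lemma}\label{tree}
Let $t\in I$ and $g,g'\in F$. The clusters of $(go,g'o)$ correspond, in order and with labels, to the edges of the geodesic from $g$ to $g'$ in the Cayley tree of $F$. If $e$ corresponds to the edge from $h$ to $hs_e$, then $\pi_e(g''o)=h^{-1}g''$ for all $g''\in F$.
\end{lemma}

\begin{proof}
Put $x=go$ and $y=g'o$. For each distinguished point $c\in[x,y]$, the subsegment $m_c$ of length $2L$ centred at $c$ is a marker labelled by the corresponding letter. By \eqref{visual}, $r_{m_c}(x,y)\le\eta<t$. These markers lie in distinct clusters.

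Conversely, let $m$ be active for $(x,y)$, with types $(i,j)$. Since $i\ne j$, Lemma~\ref{geom}(c) forces $\hat z$ to be within $B$ of a cut point $c$, and forces the two pieces at $c$ to have indices $(i,j)$. So $c$ is distinguished, and $d(z,c)\le B+3\delta\le D$. This proves the first assertion.

Let $c$ belong to the edge from $h$ to $hs_e$, and write $m_c=[p,q]$. Suppose that $g''$ lies on the same side of this edge as $hs_e$, and put $u=g''o$. The reduced words for $g^{-1}g'$ and $g^{-1}g''$ agree up to and including this letter. Hence $[x,u]$ passes within $2R_0$ of the end $c^+$ of the piece of $[x,y]$ starting at $c$. It follows that
\[
\pos_{xy}(u)\ge d(x,c^+)-2R_0\ge\pos_{xy}(c)+L .
\]
By \eqref{pos}, $(u|y)_c\ge L$. Thus $\rho_c(u,q)\le\rho_c(u,y)+\rho_c(y,q)\le2\eta<t$, so $u$ is ahead of $m_c$.

The cluster of $(x,u)$ containing $m_c$ has its distinguished point within $D$ of $c$. The distinguished point of our edge on $[x,u]$ is within $2R_0$ of $c$. These two points coincide, because pieces are longer than $D+2R_0$. Hence $\pi_e(u)=h^{-1}g''$. The case of $g''$ on the other side of the edge is symmetric.
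\end{proof}

\subsection{Averaging over the threshold}
Let $V\subset X$ be finite and let $t\in I$. A marker $m$ is \emph{good} if the following two conditions hold.
\begin{itemize}
\item $V=V^-\sqcup V^+$ with both parts nonempty, where the points of $V^-$ are behind $m$ and the points of $V^+$ are ahead of $m$.
\item For $(x,y)\in V^-\times V^+$, the element $w_m^+(x,y)$ does not depend on $x$, and $w_m^-(x,y)$ does not depend on $y$.
\end{itemize}
A cluster of a pair $(x,y)\in V^2$ is \emph{good} if it contains a good marker, and \emph{bad} otherwise. Let $\bad_t(V)$ be the total number of bad clusters of all pairs in $V^2$.

\begin{lemma}\label{average}
The function $t\mapsto\bad_t(V)$ is bounded above by a step function whose mean over $I$ is at most a constant depending only on $|V|$ and the constants of \S\ref{constants}.
\end{lemma}

\begin{proof}
In this proof $C$ denotes constants of that kind. Call the clusters for the largest threshold $3\eta$ \emph{sites}. For a site $E$ of $(x,y)$ put $r(E)=\inf_{m\in E}r_m(x,y)$. Every cluster for the threshold $t$ lies in a site. The site $E$ contains exactly one such cluster if $t>r(E)$, and none otherwise.

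Fix $(x,y)\in V^2$. For each site $E$ choose the centre $z_E$ of one of its markers, and put
\[
h(E)=\min_{u\in V}|\pos_{xy}(u)-\pos_{xy}(z_E)| .
\]
The numbers $\pos_{xy}(z_E)$ are $1$-separated, so $\sum_Ee^{-\eps h(E)}\le C$. It therefore suffices to fix $E$, put $h=h(E)$, and prove the following claim.

\begin{quote}
After discarding from $I$ finitely many intervals of total length at most $Ce^{-\eps h}$, the site $E$ contains no bad cluster for any remaining $t$.
\end{quote}

This is trivial if $h=0$. Assume $h>0$, and let $V^\pm$ be the set of $u\in V$ with $\pm(\pos_{xy}(u)-\pos_{xy}(z_E))>0$. Then $x\in V^-$ and $y\in V^+$.

\emph{The first condition.} Let $m\in E$ have centre $z$. By \eqref{pos},
\begin{equation}\label{deep}
(x'|x)_z\ge h-D\quad(x'\in V^-),\qquad (y'|y)_z\ge h-D\quad(y'\in V^+).
\end{equation}
With $\theta=e^{-\eps(h-D)}$, the triangle inequality for $\rho_z$ gives $r_m(x',y')\le r_m(x,y)+\theta$. Discard the interval $[r(E),r(E)+\theta]$. For each remaining $t>r(E)$, some marker $m_t\in E$ is then active for all pairs in $V^-\times V^+$.

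If no such $t$ remains, we are done. Otherwise fix one of these markers, call it $m_*$, and let $z_*$ be its centre. For each pair in $V^-\times V^+$, all the $m_t$ lie in the same site as $m_*$, since their centres are within $D$ of $z_*$.

\emph{The second condition.} Let $x',x''\in V^-$ and $u\in V^+$. By \eqref{pos}, \eqref{deep} and Lemma~\ref{geom}(a),
\[
\pos_{x'u}(z_*)-\pos_{x'u}(x'')=(x''|x')_{z_*}-(x''|u)_{z_*}\ge h-D-3\delta .
\]
Let $E_j$ be the $j$-th site of $(x',u)$ after that of $m_*$, and let $m'\in E_j$ have centre $z'$. Then $\pos_{x'u}(z')\ge\pos_{x'u}(z_*)+j$. Using \eqref{pos} again, we get $(x''|x')_{z'}\ge h-D-3\delta+j$. Hence
\[
r_{m'}(x'',u)\le r_{m'}(x',u)+\theta_j,\qquad \theta_j=e^{-\eps(h-D-3\delta+j)} .
\]
Discard the intervals $[r(E_j),r(E_j)+\theta_j]$ for all $j$ and all choices of $x',x'',u$. Their total length is at most $Ce^{-\eps h}$.

Let $t>r(E)$ be a remaining threshold. Each cluster of $(x',u)$ after that of $m_t$ now contains a marker that is also active for $(x'',u)$. Choose one from each. These markers lie in distinct clusters of $(x'',u)$, since their centres are more than $D$ apart. By \eqref{order}, they occur there in the same order and after $m_t$. Exchanging $x'$ and $x''$ shows that the two pairs have equally many clusters after that of $m_t$. Therefore $w^+_{m_t}(x',u)=w^+_{m_t}(x'',u)$.

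The same argument with directions reversed treats $w^-_{m_t}$, at the cost of further intervals of total length at most $Ce^{-\eps h}$. For all remaining $t>r(E)$, the marker $m_t$ is good. This proves the claim.
\end{proof}

\subsection{Proof of Proposition~\ref{ext}}
For a tuple $\tau$ of elements of $F$, possibly empty, put
\[
\langle s;\tau\rangle=\begin{cases}(1,s,\tau)&s\in\{a,b\},\\-(s,1,\tau)&s\in\{a^{-1},b^{-1}\}.\end{cases}
\]
In $C_*(F)$ we have
\begin{equation}\label{edge}
\langle s^{-1};s^{-1}\tau\rangle=-\langle s;\tau\rangle,\qquad
\partial\langle s;\tau\rangle=(s,\tau)-(1,\tau)+\langle s;\partial\tau\rangle .
\end{equation}
In the second formula $\tau$ is nonempty, and the boundary of a one-term tuple is the empty tuple. For $x,y\in X$ and a tuple $\tau$ of points of $X$, define
\[
\gamma_t(x,y;\tau)=\sum_{e\text{ cluster of }(x,y)}\langle s_e;\pi_e(\tau)\rangle,\qquad
\Psi_t(x_0,\dots,x_n)=-\gamma_t(x_0,x_1;x_1,\dots,x_n).
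\]
These expressions are $G$-invariant, and $\Psi_t$ vanishes if two consecutive $x_j$ are equal.

For fixed arguments they are step functions of $t$. Indeed, they are determined by the answers to finitely many questions of two kinds: whether a given site contains an active marker, and whether given sites of two pairs share a marker active for both pairs. Each answer is monotone in $t$. We can thus define $\Psi\colon C_n(G)\to C_{n+1}(F)$ by
\[
\Psi(g_0,\dots,g_n)=\frac1\eta\int_I\Psi_t(g_0o,\dots,g_no)\,dt .
\]

Let $n\ge2$. Put $\sigma=(x_0,\dots,x_n)$, $\tau=(x_1,\dots,x_n)$ and $\tau'=(x_2,\dots,x_n)$. When we expand with \eqref{edge}, the terms that omit some $x_j$ with $j\ge2$ cancel. This leaves $(\partial\Psi_t+\Psi_t\partial)\sigma=U_t-T_t$, where
\begin{align*}
U_t&=\sum_{e\text{ cluster of }(x_0,x_1)}\big[(1,\pi_e(\tau))-(s_e,\pi_e(\tau))\big],\\
T_t&=\gamma_t(x_0,x_1;\tau')+\gamma_t(x_1,x_2;\tau')-\gamma_t(x_0,x_2;\tau').
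\end{align*}

\emph{Restriction to $F$.} Suppose $x_j=g_jo$ with $g_j\in F$. By Lemma~\ref{tree}, the terms of $T_t$ cancel edge by edge in the Cayley tree. The sum $U_t$ telescopes to
\[
(g_0,g_1,\dots,g_n)-(g_1,g_1,\dots,g_n)=(g_0,\dots,g_n).
\]
So $\Theta$ is the identity on $C_n(F)$.

\emph{Good markers.} For general $\sigma$, let $V=\{x_0,\dots,x_n\}$. Let $m$ be good, let $(x,y)\in V^-\times V^+$, and let $e$ be the cluster of $(x,y)$ containing $m$. By the definition of goodness, $\pi_m:=\pi_e|_V$ does not depend on $(x,y)$. The marker $\bar m$ is also good, and the definitions give
\begin{equation}\label{develop}
\pi_{\bar m}=s_m^{-1}\pi_m,\qquad w(x,y)=\pi_m(x)^{-1}\pi_m(y)\quad\text{for }(x,y)\in V^-\times V^+ .
\end{equation}

\emph{The bound on $T_t$.} Call two good markers equivalent if they have the same $V^\pm$ and their centres are within $D$. By Lemma~\ref{geom}(b), good markers in the same cluster are equivalent. So the good clusters of a pair $(x,y)\in V^2$ correspond bijectively to the equivalence classes with $x\in V^-$ and $y\in V^+$.

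The chain $\langle s_m;\pi_m(\tau')\rangle$ depends only on the class $[m]$. By \eqref{edge} and \eqref{develop}, it changes sign when $m$ is reversed. The good clusters therefore contribute
\[
\frac12\sum_{[m]}\big(\mathbf 1_{V^+(m)}(y)-\mathbf 1_{V^+(m)}(x)\big)\,\langle s_m;\pi_m(\tau')\rangle
\]
to $\gamma_t(x,y;\tau')$, where the sum is over all classes. These contributions cancel in $T_t$. Hence
\begin{equation}\label{Tbound}
\|T_t\|\le3\bad_t(V).
\end{equation}
The same argument applies if $\tau'$ is replaced by the empty tuple.

\emph{The bound on $U_t$.} Let $e,e'$ be consecutive clusters of $(x_0,x_1)$ containing good markers $m,m'$ with the same $V^\pm$. The equality
\[
\pi_m(u)=s_m\pi_{m'}(u)
\]
holds for $u=x_0$ and $u=x_1$ because the clusters are consecutive. By \eqref{develop}, $\pi_m(u)=\pi_m(x_0)w(x_0,u)$ on $V^+$ and $\pi_m(u)=\pi_m(x_1)w(u,x_1)^{-1}$ on $V^-$, and likewise for $m'$. So the equality holds on all of $V$. Hence $(s_e,\pi_e(\tau))=(1,\pi_{e'}(\tau))$ in $C_n(F)$.

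Thus $U_t$ telescopes along every block of consecutive good clusters with the same $V^\pm$. By Lemma~\ref{geom}(b), the set $V^-$ can only grow as we move along the good clusters, so it takes at most $n$ values. Count each bad cluster as a block by itself. There are then at most $n+2\bad_t(V)$ maximal blocks, and each contributes a chain of norm at most $2$. Together with \eqref{Tbound}, this gives
\[
\|(\partial\Psi_t+\Psi_t\partial)\sigma\|\le2n+7\bad_t(V).
\]
By Lemma~\ref{average}, $\Theta$ is bounded. This proves (i).

\emph{Quasimorphisms.} Define $W,\Gamma\colon C_1(G)\to C_1(F)$ by letting $W(g_0,g_1)$ and $\Gamma(g_0,g_1)$ be the means over $t$ of $(1,w(g_0o,g_1o))$ and of $\gamma_t(g_0o,g_1o;\emptyset)$. For a cluster $e$ of $(x,y)$, the element $\pi_e(y)$ is the product of the labels from $e$ onwards. So \eqref{edge} and telescoping give $W=\partial\Psi+\Gamma$. Hence $W\partial=\partial\Theta+\Gamma\partial$ on $C_2(G)$.

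The map $\Gamma\partial$ is bounded, by \eqref{Tbound} for the empty tuple and Lemma~\ref{average}. It takes values in the span of $(1,a)$ and $(1,b)$. View $\phi\in Q(F)$ as the functional $(h,h')\mapsto\phi(h^{-1}h')$ on $C_1(F)$. Then $\phi\partial$ is bounded, and so $\phi W\partial$ is bounded. This says that $g\mapsto\phi(W(1,g))$ is a quasimorphism on $G$. It depends only on $go$, and it extends $\phi$ by Lemma~\ref{tree}. This proves (ii). \qed

\section{Products}

\begin{proposition}\label{prod}
Let $G$ act isometrically on geodesic hyperbolic spaces $X_1,\dots,X_k$, and let $o_i\in X_i$. Let $H_1,\dots,H_k$ be pairwise commuting subgroups of $G$. Suppose that, for each $i$:
\begin{itemize}
\item $H_i$ contains six elements that are loxodromic and pairwise unrelated for the action of $G$ on $X_i$;
\item $H_j$ fixes $o_i$ for all $j\ne i$.
\end{itemize}
Then $G$ has property $(\mathrm E_k)$.
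\end{proposition}

\begin{proof}
Proposition~\ref{ext} gives free subgroups $K_i\le H_i$ of rank two and maps $\Psi_i,\Theta_i$. Put $K=K_1\times\dots\times K_k$, and let $\iota\colon K\to G$ be multiplication. We have $\iota(h)o_i=\pr_i(h)o_i$. So $\iota$ is injective, and
\begin{equation}\label{proj}
\Theta_i\circ\iota=\pr_i\quad\text{on }C_n(K),\ n\ge2 .
\end{equation}

(1) Homogeneous quasimorphisms are additive on commuting elements. So every $\phi\in Q(K)$ has the form $\sum_i\phi_i\circ\pr_i$ with $\phi_i\in Q(K_i)$. The sum of the extensions of the $\phi_i$ given by Proposition~\ref{ext}(ii) restricts to $\phi$. So does its homogenization.

(2) We first complete $\Theta_i$ to a bounded chain map in all degrees, using a standard $\ell^1$-filling (compare \cite{Mi}). Define $\kappa\colon\widehat C_1(K_i)\to\widehat C_2(K_i)$ by
\[
\kappa(1,h)=\sum_{j\ge0}2^{-j-1}\big(1,h^{2^j},h^{2^{j+1}}\big),
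\]
and let $\kappa=0$ in other degrees. Then $\partial\kappa=\id$ in degree one. So $J=\id-\partial\kappa-\kappa\partial$ is a bounded chain map that vanishes in degree one and is boundedly homotopic to the identity.

Define $\Phi_i\colon C_*(G)\to\widehat C_*(K_i)$ to be the identity of $\mathbb R$ in degree zero, zero in degree one, and $J\Theta_i$ in higher degrees. It is a chain map, because $\partial\Theta_i=\Theta_i\partial$ in degrees at least three and $\partial J=0$ in degree two. It is bounded in each degree, and \eqref{proj} gives $\Phi_i\iota=J\pr_i$ in all degrees.

Let $\Delta\colon G\to G^k$ be the diagonal, and put
\[
\Pi=\sh\circ(\Phi_1\otimes\dots\otimes\Phi_k)\circ\AW\circ\Delta\colon C_*(G)\to\widehat C_*(K).
\]
This chain map is bounded in each degree. By naturality, $\Pi\iota=\sh\circ J^{\otimes k}\circ\AW$, which is boundedly homotopic to the inclusion $C_*(K)\to\widehat C_*(K)$. Therefore $\iota^*\Pi^*=\id$ on $H_b^*(K)$.

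(3) The spaces $\EH^2(F_2)$ and $\EH^3(F_2)$ have dimension $2^{\aleph_0}$ (\cite{Brooks,Mi,So}; see also \cite{FPS}). Write $n=n_1+\dots+n_l$ with $l\le k$ and all $n_i\in\{2,3\}$. Let $c_i$ be a bounded $n_i$-cocycle on $K_i$. Then $c_i\Theta_i=(c_i\Psi_i)\partial$ is a bounded cocycle on $G$ and an ordinary coboundary. The same is therefore true of
\[
c_1\Theta_1\smile\dots\smile c_l\Theta_l .
\]
By \eqref{proj}, this cocycle restricts to the cross product $c_1\times\dots\times c_l$ on $K_1\times\dots\times K_l$. Fix $c_2,\dots,c_l$ with classes of positive seminorm, and let $c_1$ vary. It remains to show that if $[c]\in H_b^p(H)$ and $[c']\in H_b^q(H')$ have positive seminorm, then so does $[c\times c']$.

By Hahn--Banach, there is a continuous functional $\xi$ on the bounded $q$-cochains of $H'$ that vanishes on coboundaries of bounded cochains and has $\xi(c')=1$. For a bounded cochain $\omega$ on $H\times H'$ put
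\[
(\omega/\xi)(\sigma)=\xi\big(\tau\mapsto\omega(\sh(\sigma\otimes\tau))\big).
\]
The operator $\omega\mapsto\omega/\xi$ is bounded. It commutes with the coboundary, because $\sh$ is a chain map and $\xi$ kills coboundaries. Since $\AW\circ\sh=\id$, it sends $c\times c'=(c\otimes c')\circ\AW$ to $c$. So if $[c\times c']$ had seminorm zero, so would $[c]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Under the hypothesis, \cite[Proposition~2]{BF} provides an infinite sequence of loxodromic elements with $f_i\not\sim f_j^{\pm1}$ for $i\ne j$. Apply Proposition~\ref{prod} with $k=1$.
\end{proof}

\section{The torus and the projective plane}

In this section $\Sigma$ is the flat torus $\mathbb R^2/\mathbb Z^2$ or the round projective plane $\RP$. A \emph{curve in $\Sigma$} is a topologically embedded nonseparating circle, not an isotopy class. A \emph{line} is a horizontal circle in the torus, or a projective line in $\RP$.

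\subsection{A hyperbolic space}
Let $P\subset\Sigma$ be finite with $|P|\ge3$. Consider the graph whose vertices are the isotopy classes of nonseparating simple closed curves in $\Sigma\setminus P$, two classes being adjacent if they have representatives meeting at most once. Let $d_P$ be its metric. We use the following theorem of Rasmussen \cite[Theorem~1.1 and \S3]{Ra} for the torus and Kuno \cite[Theorem~1.1]{Ku} for $\RP$ (see also \cite[\S3]{Bo2}):
\begin{quote}
\emph{These graphs are connected and hyperbolic, with a constant independent of $P$.}
\end{quote}
For curves $u,v$ in $\Sigma$ put $d(u,v)=\sup_Pd_P(u,v)$, the supremum being over the sets $P$ disjoint from $u\cup v$. This is a variant of the fine curve graph metric of \cite{BHW}.

\begin{lemma}
The function $d$ is a finite, $\Homeo(\Sigma)$-invariant pseudometric that satisfies the four-point hyperbolicity condition. Any two lines are at distance at most one.
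\end{lemma}

\begin{proof}
Invariance and the last assertion are clear. Enlarging $P$ does not decrease $d_P$. Moving the points of $P$ within small discs disjoint from $u\cup v$ does not change $d_P(u,v)$. Since curves are nowhere dense, such a move can make $P$ avoid any finite family of curves. By taking unions, we see that the distances $d$ within a finite family are simultaneously approximated by a single $d_P$, and attained if they are finite. This gives the triangle inequality, and also the four-point condition once $d$ is known to be finite.

The group $\Homeo(\Sigma)$ is generated by homeomorphisms supported in small discs \cite{EK}, together with the elementary matrices of $\mathrm{GL}_2(\mathbb Z)$ in the case of the torus. Each generator moves some line a distance at most one. So the set of curves at finite distance from the lines is invariant. Since $\Homeo(\Sigma)$ acts transitively on curves, $d$ is finite.
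\end{proof}

Let $X_\Sigma$ be the injective hull of the associated metric space. The injective hull of a metric space is geodesic, contains the space isometrically, inherits its isometric group actions, and inherits the four-point condition \cite[Propositions~1.3 and~3.7]{La}. So $\Homeo(\Sigma)$ acts on the geodesic hyperbolic space $X_\Sigma$.

\subsection{Growth of intersection numbers}
Let $Z$ be a torus with at least two punctures or a sphere with at least five. Let $\mathcal C(Z)$ be its curve graph, and let $i$ denote geometric intersection number. We use the standard theory of pseudo-Anosov maps and measured foliations \cite{FLP}. We also use that $d_{\mathcal C(Z)}\le2i+1$ and that pseudo-Anosov maps have positive translation length on $\mathcal C(Z)$ \cite{MM}.

\begin{lemma}\label{growth}
Let $\varphi$ be a pseudo-Anosov mapping class of $Z$ with dilatation $\lambda$, and let $\mathcal B$ be a bounded set of vertices of $\mathcal C(Z)$. There are $c>0$ and $n_0$ such that $i(u,\varphi^nv)\ge c\lambda^n$ for all $u,v\in\mathcal B$ and $n\ge n_0$.
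\end{lemma}

\begin{proof}
Let $\mu^\pm$ be the invariant measured foliations, with $\varphi\mu^\pm=\lambda^{\pm1}\mu^\pm$ and $i(\mu^+,\mu^-)=1$. Only multiples of $\mu^\pm$ have zero intersection with $\mu^\pm$. So $\ell(\nu)=i(\nu,\mu^+)+i(\nu,\mu^-)$ is continuous, homogeneous, and positive on nonzero measured foliations. Hence $\{\ell=1\}$ is compact, and $\ell$ is comparable to hyperbolic length. In particular, $\ell\ge\ell_0>0$ on essential curves.

No sequence in $\mathcal B$ converges projectively to $\mu^+$ or $\mu^-$, by the following argument of Kobayashi and Luo (see \cite{MM}). If $u_j$ converges projectively to $\mu^\pm$ and $i(u_j,u_j')=0$, then so does $u'_j$. Iterating along paths of bounded length would give the same for a constant sequence of curves, which is absurd.

So there is $\kappa>0$ with $i(u,\mu^\pm)\ge\kappa\ell(u)$ for all $u\in\mathcal B$. For $v\in\mathcal B$ we obtain
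\[
\ell(\varphi^nv)\ge\kappa\lambda^n\ell(v),\qquad i(\varphi^nv,\mu^+)\le\lambda^{-n}\ell(v).
\]
By compactness, $\varphi^nv/\ell(\varphi^nv)\to\mu^+$ uniformly in $v\in\mathcal B$. Uniform continuity of $i$ on $\{\ell=1\}^2$ gives, for all large $n$,
\[
i(u,\varphi^nv)\ge\tfrac\kappa2\,\ell(u)\,\ell(\varphi^nv)\ge\tfrac12\kappa^2\ell_0^2\lambda^n.\qedhere
\]
\end{proof}

\subsection{Unrelated elements}
Let $Y$ be a pair of pants, a M\"obius band or a one-holed torus. Let $H_Y$ be the group of time-one maps of smooth isotopies compactly supported in the interior of $Y$. Suppose that $Y'\to Y$ is a finite connected cover, and that $Y'$ is smoothly embedded in $\Sigma$ with complement a union of open discs.

View $Y$ as a disc with bands attached. Let $\alpha$ bound a slightly smaller copy of this disc. Take an embedded star with its centre inside $\alpha$ and one leg for each band, where the leg runs through its band and ends just inside $\alpha$. Let $\beta$ bound a thin neighbourhood of the star. Then $\alpha$ and $\beta$ are transverse, they intersect, and each bounds a disc in the interior of $Y$. The components of $Y\setminus(\alpha\cup\beta)$ are discs and collars of the components of $\partial Y$.

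The preimage of $\alpha\cup\beta$ in $Y'$ therefore cuts $\Sigma$ into discs. There are at least five of them, by an Euler characteristic count. Let $P$ consist of one point in each.

Let $T_\alpha,T_\beta$ be smooth Dehn twists, in either direction, supported in thin annuli whose preimages avoid $P$. Each is isotopic to the identity within a disc, so
\[
f_N=T_\beta^NT_\alpha^N\in H_Y .
\]
Lift these isotopies to $Y'$ and extend by the identity. This gives diffeomorphisms $\bar T_\alpha$, $\bar T_\beta$ and $\bar f_N=\bar T_\beta^N\bar T_\alpha^N$ of $\Sigma$, all fixing $P$. Fix a smooth curve $o$ in $\Sigma$ that lies in the interior of $Y'$ and avoids $P$.

\begin{proposition}\label{unrel}
There are $N_1,\dots,N_6$ such that $\bar f_{N_1},\dots,\bar f_{N_6}$ are loxodromic and pairwise unrelated for the action of $\Homeo(\Sigma)$ on $X_\Sigma$.
\end{proposition}

\begin{proof}
Let $Z$ be $\Sigma\setminus P$ if $\Sigma$ is the torus, and its orientation double cover if $\Sigma=\RP$. A curve $u$ in $\Sigma$ avoiding $P$ has as preimage a single essential curve $\tilde u$ in $Z$. For $\RP$ this holds because $u$ is one-sided and the deck transformation exchanges the two sides of $\tilde u$. For curves $u,v$ avoiding $P$ we have
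\begin{equation}\label{lift}
i(\tilde u,\tilde v)\le2|u\cap v|,\qquad d_{\mathcal C(Z)}(\tilde u,\tilde v)\le5d_P(u,v)\le5d(u,v).
\end{equation}

\emph{Step 1: the dilatations tend to infinity.}
Let $\mathbf A,\mathbf B$ be the preimages of $\alpha,\beta$ in $Z$. Every complementary region of $\mathbf A\cup\mathbf B$ is a once-punctured disc, and every component of either one meets the other. So $\mathbf A$ and $\mathbf B$ are in minimal position, each consists of pairwise non-isotopic essential curves, and together they fill $Z$.

The map $\bar f_N$ lifts to $\varphi_N=T_{\mathbf B}^NT_{\mathbf A}^N$. Here $T_{\mathbf A}$ is a product of one left or right twist about each component of $\mathbf A$, and likewise for $T_{\mathbf B}$. Ivanov's inequality \cite[Lemma~4.2]{Iv} states that a multitwist $T=\prod_jT_{a_j}^{n_j}$ satisfies
\[
i(Tc,c')\ge\sum_j(|n_j|-2)\,i(c,a_j)\,i(a_j,c')-i(c,c').
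\]
Summing over the components $c'$ of $\mathbf B$, we get, for every essential curve $c$ and $N\ge5$,
\[
i(T_{\mathbf A}^{\pm N}c,\mathbf B)\ge(N-2)\,i(c,\mathbf A)-i(c,\mathbf B),\qquad i(T_{\mathbf A}^{\pm N}c,\mathbf A)=i(c,\mathbf A).
\]
The same holds with $\mathbf A$ and $\mathbf B$ exchanged.

If $i(c,\mathbf A)\ge i(c,\mathbf B)$, then $i(c,\mathbf A)\ge1$, and applying these inequalities alternately gives $i(\varphi_N^nc,\mathbf A)\ge(N-3)^{2n}$ for $n\geq 0$. Otherwise we get $i(\varphi_N^{-n}c,\mathbf B)\ge(N-3)^{2n}$ in the same way. So $\varphi_N$ has no periodic essential curve. It is therefore pseudo-Anosov, with dilatation $\lambda_N\ge(N-3)^2$.

\emph{Step 2: the translation lengths stay bounded.}
Let $\tau_N$ be the stable translation length of $\bar f_N$ on $X_\Sigma$. Step~1 and \eqref{lift} give $\tau_N>0$ for $N\ge5$. The map $\bar T_\alpha$ is supported in a disjoint union of closed discs, so it fixes some curve $u_\alpha$. Likewise $\bar T_\beta$ fixes a curve $u_\beta$. Hence $\tau_N\le d(u_\alpha,\bar f_Nu_\alpha)\le2d(u_\alpha,u_\beta)$, and
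\begin{equation}\label{ratio}
\frac{\log\lambda_N}{\tau_N}\longrightarrow\infty\qquad(N\to\infty).
\end{equation}

\emph{Step 3: related elements.}
Let $M,N\ge5$, and let $\Lambda_M\ge1$ be a Lipschitz constant for $\bar f_M^{\pm1}$ on $\Sigma$. We claim that if $\bar f_M$ and $\bar f_N$ are related, then
\begin{equation}\label{compare}
\frac{\log\lambda_N}{\tau_N}\le\frac{\log\Lambda_M}{\tau_M}.
\end{equation}
By relatedness, after translating along the two orbits, there are $g_j\in\Homeo(\Sigma)$ and integers $n_j\to\infty$, $|m_j|\to\infty$ such that
\[
d(o,g_jo)\quad\text{and}\quad d(\bar f_N^{n_j}o,\;g_j\bar f_M^{m_j}o)
\]
are bounded. In particular, $|m_j|/n_j\to\tau_N/\tau_M$.

The smooth curve $\bar f_M^{m_j}o$ has length $O(\Lambda_M^{|m_j|})$. The mean number of intersections of a smooth curve with a line is at most a constant times its length. This follows from Crofton's formula on $\RP$, and from projection to the vertical circle on the torus. So some line $l_j$ meets $\bar f_M^{m_j}o$ transversely in $O(\Lambda_M^{|m_j|})$ points. Put $u_j=g_jl_j$ and $v_j=g_j\bar f_M^{m_j}o$. Then
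\[
|u_j\cap v_j|=O(\Lambda_M^{|m_j|}),\qquad d(u_j,o)=O(1),\qquad d(v_j,\bar f_N^{n_j}o)=O(1).
\]

The curves $o$ and $\bar f_N^{n_j}o$ avoid $P$. We can thus move $u_j\cup v_j$ off $P$ by a homeomorphism supported in small discs disjoint from these two curves. This changes none of the three quantities above. By \eqref{lift}, the curves $\tilde u_j$ and $\varphi_N^{-n_j}\tilde v_j$ then stay in a bounded subset of $\mathcal C(Z)$. Lemma~\ref{growth} gives, for large $j$,
\[
c\lambda_N^{n_j}\le i(\tilde u_j,\tilde v_j)=O(\Lambda_M^{|m_j|}).
\]
Taking logarithms and dividing by $n_j$ proves \eqref{compare}.

By \eqref{ratio} and \eqref{compare}, each $\bar f_M$ is unrelated to $\bar f_N$ for all sufficiently large $N$. Choose $5\le N_1<\dots<N_6$ inductively.
\end{proof}

\section{Proofs of Theorems~\ref{A} and~\ref{B}}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $Y_1,\dots,Y_k$ be the given subsurfaces, which we may take to be smooth. The subgroups $H_{Y_i}\le G$ commute pairwise. Fix $i$ and write $Y=Y_i$. We construct the space $X_i$ required by Proposition~\ref{prod}.

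If $Y$ is a M\"obius band, put $Y'=Y$. If $Y$ is a pair of pants, let $Y'\to Y$ be the triple cover defined by sending each of the three oriented boundary components to $1\in\mathbb Z/3$. Then $Y'$ has Euler characteristic $-3$ and three boundary components, so it is a torus with three holes.

Let $S'\to S$ be the cover corresponding to $\pi_1(Y')\le\pi_1(S)$. The surface $Y'$ embeds in $S'$ by a homotopy equivalence, and its complement consists of one open annulus for each boundary component. So the end compactification of $S'$ is $Y'$ with discs attached. Identify it with $\Sigma=\RP$ or $\Sigma=\mathbb R^2/\mathbb Z^2$ by a homeomorphism that is smooth on $Y'$.

Given $f\in G$, choose an isotopy from the identity to $f$ and lift it to $S'$, starting at the identity. Let $\vartheta(f)\in\Homeo(\Sigma)$ be the extension of the endpoint of the lift.

This does not depend on the isotopy. Indeed, under a loop of homeomorphisms a base point traces a central element of $\pi_1(S)$. So it suffices to check that the centre of $\pi_1(S)$ lies in $\pi_1(Y')$. The centre is trivial unless $S$ is the open M\"obius band or the Klein bottle, and in these cases $Y'=Y$ is a M\"obius band. In the first case $\pi_1(Y)=\pi_1(S)$. In the second, the complement of $Y$ is another M\"obius band, and the centre is generated by $\partial Y$.

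Thus $\vartheta\colon G\to\Homeo(\Sigma)$ is well defined. It is a homomorphism, since the lift of a product of isotopies is the product of the lifts. Let $G$ act on $X_i=X_\Sigma$ through $\vartheta$, and let $o_i$ be the curve $o\subset Y'$ of the previous section.

For $j\ne i$, an isotopy supported in $Y_j$ lifts to one that is stationary on $Y'$. So $H_{Y_j}$ fixes $o_i$. For $f_N\in H_Y$, the maps $\vartheta(f_N)$ and $\bar f_N$ preserve $Y'$ and agree on it. Hence $\vartheta(f_N)^no_i=\bar f_N^no_i$ for all $n\in\mathbb Z$. By Proposition~\ref{unrel}, the elements $f_{N_1},\dots,f_{N_6}\in H_Y$ are loxodromic and pairwise unrelated for the action of $G$ on $X_i$. Proposition~\ref{prod} now gives $(\mathrm E_k)$.

If $\pi_1(S)$ is not finitely generated, then $S$ contains compact $\pi_1$-injective subsurfaces of arbitrarily negative Euler characteristic. It therefore contains arbitrarily many disjoint $\pi_1$-injective pairs of pants, and $(\mathrm E_k)$ holds for every $k$.
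\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
If $g=1$, then $S$ is the torus or $\RP$. Take $\Sigma=S$, and let $Y=Y'$ be the complement of an open disc. The elements $\bar f_N$ lie in $\Diff_0(S)$, so Propositions~\ref{unrel} and~\ref{prod} give $(\mathrm E_1)$.

Let $g\ge2$. If $S$ is orientable, it decomposes into $2g-2$ pairs of pants. If $S$ is nonorientable, it decomposes into $g$ M\"obius bands and $g-2$ pairs of pants. In both cases there are $2g-2$ pieces, and all are $\pi_1$-injective. Shrink them slightly to make them disjoint, and apply Theorem~\ref{B}.
\end{proof}

\end{document}
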